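\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}

\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\tr{{\rm tr\,}}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\begin{center}
\textbf{ON SUBGRAPHS OF CAYLEY SUM GRAPHS\\ DEFINED BY RANDOM MULTIPLICATIVE FUNCTIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
Abstract.
\end{center}

{\it\small
We prove a qualitative form of the Paley graph conjecture for Steinhaus and Rademacher random multiplicative functions $f$. Almost surely,
$\sum_{x\in X,\,y\in Y}f(x+y)=o(|X||Y|)$ simultaneously for all $X,Y\subset\{1,\dots,N\}$ of size at least $(\log N)^{w(N)}$, where $w$ tends to infinity arbitrarily slowly. The main step is a deterministic theorem of Erd\H os--Tur\'an type. If two sets of integers have at least $(s+2)^{C(\delta)}$ elements each, then at most a proportion $\delta$ of their sums are composed of $s$ given primes. The theory of unit equations gives this only for sets of size exponential in $s$.
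}

\section{Introduction}

A set $A$ in an abelian group defines the {\it Cayley sum graph}, in which $x$ and $y$ are adjacent when $x+y\in A$. For a function $F$ and finite non-empty sets $X,Y$ put
$$
\sigma_F(X,Y)=\frac1{|X||Y|}\sum_{x\in X}\sum_{y\in Y}F(x+y).
$$
If $F=1_A-\frac12$, this is the deviation from $\frac12$ of the edge density between $X$ and $Y$. The {\it Paley graph conjecture} (see \cite{CG}) asserts that $\sigma_\chi(X,Y)\ll_\eps q^{-c(\eps)}$ for every non-principal character $\chi$ modulo a prime $q$ and all sets of residues with $|X|,|Y|\ge q^\eps$. Even the estimate $o(1)$ is unknown for sets of size $\sqrt q$. Explicit functions with cancellation on much smaller sets are now known \cite{Lewko,Li23,Li26}, but they are not multiplicative characters.

The usual random model for this problem replaces $\chi$ by independent signs; see Green \cite{Green} and Mrazovi\'c \cite{M}. Improving a result of \cite{M}, Konyagin and Shkredov \cite{KS} obtained the following.

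\begin{theorem}\label{t:KS}
Let $A$ be a uniformly random subset of an abelian group of order $N$, let $F=1_A-\frac12$, and let $w(N)\to\infty$. With probability $1-o(1)$ one has $\sigma_F(X,Y)=o(1)$ for all $X,Y$ with
$$
|X|\ge w(N)\log N(\log\log N)^2,\qquad |Y|\ge w(N)\log N(\log\log N)^{10}.
$$
\end{theorem}

This model ignores multiplicativity, which is the defining property of a character. A model with some multiplicative structure was used in \cite{M2} to study cliques. Here we treat the two standard fully multiplicative models. The {\it Steinhaus} function is completely multiplicative, with the values $f(p)$ independent and uniform on the unit circle. The {\it Rademacher} function is multiplicative and supported on squarefree numbers, with the $f(p)$ independent uniform signs.

For these functions, the known bounds for exponential sums \cite{BNR} give cancellation in $\sigma_f(X,Y)$ for $X,Y\subset[N]:=\{1,\dots,N\}$ when $|X||Y|>N^{1+\eps}$. This is the same square root barrier as for characters. Our main result reaches sets of almost polylogarithmic size.

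\begin{theorem}\label{t:main}
Let $F$ be a Steinhaus or a Rademacher function, or let $F=1_A-\frac12$, where $A=\{n:{\rm Re}\,f(n)>0\}$ and $f$ is a Steinhaus function. Almost surely, for all sufficiently large $N$ and all $X,Y\subset[N]$ with $K:=\min\{|X|,|Y|\}\ge2$, one has
\begin{equation}\label{f:main1}
|\sigma_F(X,Y)|\ll\left(\frac{\log\log N}{\log K}\right)^{c}.
\end{equation}
If, in addition, $\log K\ge\sqrt{\log N}\,\log\log N$, then
\begin{equation}\label{f:main2}
|\sigma_F(X,Y)|\ll\exp\left(-\frac{c\log K}{\sqrt{\log N}}\right).
\end{equation}
Here $c>0$ and the implied constants are absolute.
\end{theorem}

Thus the Cayley sum graph of $A$ has density $\frac12+o(1)$ between any two subsets of $[N]$ of size $(\log N)^{w(N)}$. By the bipartite Ramsey theorem, no graph has this property for sets of size $c\log N$. For sets of size $N^\eps$ the saving is $\exp(-c\eps\sqrt{\log N})$. The first estimate also holds for almost all characters on a short initial interval.

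\begin{theorem}\label{t:char}
Let $N$ be sufficiently large and let $q\ge\exp(\log^4N)$ be prime. For all but $O(q/N^2)$ characters $\chi$ modulo $q$, estimate (\ref{f:main1}) holds with $F=\chi$ for all $X,Y\subset[N]$ with $K\ge2$.
\end{theorem}

Multiplicativity creates a difficulty which is absent from Theorem \ref{t:KS}. A large part of the sums $x+y$ might be composed of very few primes, and then there is not enough randomness for a union bound. Given a set $P$ of primes, call a non-zero integer {\it $P$-smooth} if all its prime factors belong to $P$. The next theorem removes the difficulty. It puts no restriction on the size of the integers or of the primes.

\begin{theorem}\label{t:smooth}
There is an absolute constant $C$ with the following property. Let $0<\delta\le1/2$, let $P$ be a finite set of primes, and let $X,Y\subset\Z$ be finite sets with
$$
|X|,|Y|\ge(|P|+2)^{\delta^{-C}}.
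$$
Then $x+y$ is $P$-smooth for at most $\delta|X||Y|$ pairs $(x,y)\in X\times Y$.
\end{theorem}

Erd\H os and Tur\'an \cite{ET} showed that the pairwise sums of $k$ positive integers have $\gg\log k$ distinct prime factors in total. Gy\H ory, Stewart and Tijdeman \cite{GST} proved the same bound for the sums of two sets, using Evertse's theorem on unit equations \cite{Ev}; see also \cite{EST}. That method needs $k$ to be exponential in $|P|$. Theorem \ref{t:smooth} shows that, for two sets of $k$ positive integers, any fixed positive proportion $\delta$ of the sums already involves $k^{c(\delta)}$ primes when $k$ is large. The exponent has to depend on $\delta$: take $X=Y=[k]$ and let $P$ consist of the primes up to $k^{\eps}$. Subsets of $[N]$ all of whose sums are smooth have also been studied by sieve methods \cite{EH}.

We do not obtain a power saving in Theorem \ref{t:main}, and we prove nothing about an individual character. Completely multiplicative random signs are not covered either, since for them one would have to control sums which are a smooth number times a square.

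The proof runs as follows. The logarithm of the part of $u-v$ coprime to $P$ is non-negative, and it is essentially a constant minus a Gram matrix. Smooth differences are therefore pairs of vectors with nearly maximal inner product. Using high tensor powers, we show that a large Gram matrix whose off-diagonal entries are bounded {\it from above} is close to a matrix of bounded rank. Hence a rectangle with many smooth pairs can be split into pieces on which the mean of our logarithm differs noticeably, and a concave potential shows that this cannot be repeated for long. A separate argument removes all dependence on the size of the integers. Finally, Theorem \ref{t:smooth} implies that most sums in a small random sample from $X$ and $Y$ have a prime factor of their own, and this restores independence.

Several ingredients are borrowed. Lemma \ref{l:sieve} is the inequality behind Gallagher's larger sieve \cite{Gal}. Lemma \ref{l:eig} is a variant of Sidelnikov's inequality \cite{Sid}, and the splitting process resembles weak regularity \cite{FK}. Random sampling was used for the additive model in \cite{M}. We also recall a recent announcement of a power bound in the one-set problem of \cite{ET}, based on the definiteness of the logarithmic kernel. We have not been able to consult it, and we claim neither that special case nor that idea.

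Section \ref{sec:model} treats large sets, for which a short argument suffices. Theorem \ref{t:smooth} is proved in Sections \ref{sec:gram} and \ref{sec:smooth}, and Theorems \ref{t:main} and \ref{t:char} in Sections \ref{sec:dev} and \ref{sec:main}.

\section{Definitions and preliminary results}

Logarithms are natural unless a base is shown, and all implied constants are absolute. In averages, $x,x'$ are uniform in $X$ and $y,y'$ are uniform in $Y$, all independently. A {\it rectangle} is a set $X_1\times Y_1\subset X\times Y$, and its {\it mass} is $|X_1||Y_1|/(|X||Y|)$. All vectors lie in finite-dimensional real Euclidean spaces.

For $N\ge2$ and a finite set of primes $P$, put
$$
S(z)=\sum_{p\in P,\ j\ge1,\ p^j\le2N,\ p^j|z}\log p .
$$
For $0<|z|\le2N$ we have $S(z)\le\log|z|$, with equality when $z$ is $P$-smooth. Also $S(0)\le|P|\log2N$.

\begin{lemma}\label{l:sieve}
Let $X,Y\subset[N]$ lie in intervals of lengths $\Delta,\Delta'\ge1$, and let $|X|,|Y|\ge(|P|+2)\log 2N$. Then
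$$
\E S(x+y)\le\tfrac12\log(\Delta\Delta')+1.
$$
\end{lemma}

{\bf Proof.}
For every modulus $d$,
$$
\P(d\,|\,x+y)=\sum_{b\bmod d}\P(x\equiv b)\P(y\equiv-b)\le\tfrac12\P(d\,|\,x-x')+\tfrac12\P(d\,|\,y-y').
$$
Hence $2\E S(x+y)\le\E S(x-x')+\E S(y-y')$. It remains to note that $\E S(x-x')\le\log\Delta+S(0)/|X|\le\log\Delta+1$, and similarly for $Y$.
$\hfill\Box$

\bigskip

If $\psi,\xi$ are independent random vectors and $j\ge1$, then
\begin{equation}\label{f:tensor}
\E\la\psi,\xi\ra^j=\la\E\psi^{\otimes j},\E\xi^{\otimes j}\ra .
\end{equation}
This is non-negative when $\xi$ is a copy of $\psi$. So an upper bound for inner products gives a two-sided bound on average.

\begin{lemma}\label{l:moment}
Let $t\ge1$ be an integer and $T\ge2$. Let $\psi_1,\dots,\psi_n$ be vectors such that $\|\psi_i\|^{2(2t+1)}\le n$ for all $i$ and $\la\psi_i,\psi_j\ra\le T/2$ for $i\ne j$. Then
$\E\la\psi_i,\psi_j\ra^{2t}\le T^{2t}$, where $i,j$ are independent and uniform in $[n]$.
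\end{lemma}

{\bf Proof.}
Put $Z=\la\psi_i,\psi_j\ra$. By (\ref{f:tensor}), $\E Z^{2t+1}\ge0$. Therefore
$$
\E|Z|^{2t+1}\le2\E\max\{Z,0\}^{2t+1}\le2\left((T/2)^{2t+1}+1\right)\le T^{2t+1},
$$
and H\"older's inequality finishes the proof.
$\hfill\Box$

\bigskip

The next lemma says that a Gram matrix with a bounded high moment is close to a matrix of bounded rank. It is proved in the Appendix.

\begin{lemma}\label{l:eig}
Let $t\ge1$ be an integer and $T>0$. Let $\psi$ be a random vector taking finitely many values, let $\psi'$ be an independent copy, and suppose that $\E\la\psi,\psi'\ra^{2t}\le T^{2t}$. Then the eigenvalues $\lambda_i$ of the matrix $\E\psi\psi^{\top}$ satisfy
$$
\sum_i\lambda_i^2\le T^2,\qquad\sum_{\lambda_i\le T/t}\lambda_i^2\le\frac{5T^2}{t}.
$$
\end{lemma}

\section{A model case}\label{sec:model}

For large subsets of $[N]$, smooth sums can be counted by applying Lemma \ref{l:sieve} inside residue classes. The resulting bound will give (\ref{f:main2}).

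\begin{proposition}\label{p:model}
Let $N\ge2$, let $X,Y\subset[N]$, and put $K=\min\{|X|,|Y|\}$ and $D=(|P|+2)\log2N$. The proportion of pairs $(x,y)\in X\times Y$ for which $x+y$ is $P$-smooth is
$$
\ll\exp\left(-\frac{c\,(\log K)^2}{\log N\,\log D}\right),
$$
where $c>0$ is absolute.
\end{proposition}

{\bf Proof.}
We may assume that $K\ge D^{100}$, as otherwise the bound is trivial. Put $L=\lfloor K^{1/4}\rfloor$, and cut each interval $[2^i,2^{i+1})$ meeting $[N]$ into $L$ equal parts. There are at most $DL$ parts. Those with fewer than $\sqrt K$ elements of $X$ contain in total at most $DK^{-1/4}|X|\le K^{-1/5}|X|$ elements of $X$. We discard these elements, and do the same for $Y$.

It is now enough to treat sets $X_1\subset[2^i,2^{i+1})$ and $Y_1\subset[2^j,2^{j+1})$ of size at least $\sqrt K$ which lie in intervals of lengths $2^i/L$ and $2^j/L$. Put
$$
h_1=\tfrac12(i+j)\log2,\qquad h_2=h_1-\log L+1 .
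$$
Then $1\le h_2\le h_1\le\log N$. A smooth sum from $X_1\times Y_1$ has $S(x+y)\ge h_1$. On the other hand, by Lemma \ref{l:sieve}, the mean of $S(x+y)$ is at most $h_2$ on every rectangle in $X_1\times Y_1$ whose sides have at least $D$ elements.

Let $M_t$ be the mean of $S(x+y)^t$ on $X_1\times Y_1$. Expand $S(x+y)^{t-1}$ as a sum of indicators of conditions $d\,|\,x+y$, with positive weights of total at most $D^{t-1}$. For each $d$, the pairs with $d\,|\,x+y$ form a disjoint union of rectangles, one for each residue class. Those with a side smaller than $D$ contain in total at most a proportion $2DK^{-1/2}$ of $X_1\times Y_1$. Since $S\le D$, we obtain
$M_t\le h_2M_{t-1}+2D^{t+1}K^{-1/2}$, and so
$$
M_t\le h_2^t+2tD^{t+1}K^{-1/2}.
$$
Take $t=\lfloor\log K/(8\log D)\rfloor$. By Markov's inequality, the proportion of smooth sums in $X_1\times Y_1$ is at most
$$
\frac{M_t}{h_1^t}\le\exp\left(-\frac{t(\log L-1)}{\log N}\right)+K^{-1/5}.
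$$
As $K\le N$, this gives the stated bound.
$\hfill\Box$

\section{On Gram matrices}\label{sec:gram}

Proposition \ref{p:model} says nothing when $\log K<\sqrt{\log N}$. For smaller sets we use a geometric argument.

Throughout this section $0<\delta\le1/10$, $D\ge2$, and $X,Y$ are disjoint finite sets. We are given a real number $h$ and vectors $\varphi(u)$, $u\in X\cup Y$, such that the function
$$
r(u,v)=h-\la\varphi(u),\varphi(v)\ra
$$
satisfies
\begin{equation}\label{f:r}
|r(u,v)|\le D\quad\mbox{for all }u,v,\qquad r(u,v)\ge0\quad\mbox{for }u\ne v .
\end{equation}
The diagonal values may be negative. A pair $(x,y)\in X\times Y$ is a {\it contact} if $r(x,y)\le1/100$. A set $X_1\subset X$ is {\it spread} if the mean of $r$ over ordered pairs of distinct elements of $X_1$ is at least $1$.

\begin{lemma}\label{l:split}
Let $t=\lceil20\delta^{-18}\rceil$ and $|X|,|Y|\ge(4D)^{2t+1}$. Suppose that $X$ is spread and that there are at least $\delta|X||Y|$ contacts. Then $a:=\E r(x,y)\ge1/4$, and there are $X'\subset X$, $Y'\subset Y$ with
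\begin{equation}\label{f:split}
\left|\E\,(r(x,y)-a)1_{X'}(x)1_{Y'}(y)\right|\ge\delta^{C_1}a,
\end{equation}
where $C_1$ is an absolute constant.
\end{lemma}

{\bf Proof.}
Put $b(x)=\E_{x'}r(x,x')$ and $a_X=\E b(x)$, and define $b(y)$ and $a_Y$ in the same way within $Y$. By (\ref{f:r}) and the bound on $|X|,|Y|$, all these numbers are at least $-1/16$. Since $X$ is spread, $a_X\ge7/8$. Moreover,
\begin{equation}\label{f:centroid}
2a-a_X-a_Y=\|\E\varphi(x)-\E\varphi(y)\|^2\ge0 .
\end{equation}
Hence $a\ge1/4$ and $a_X,a_Y\le2a+1/16$. The non-negative function $b+1/16$ thus has mean at most $3a$ on each of $X$ and $Y$. Call $u$ {\it exceptional} if $b(u)>24a/\delta$. At most a proportion $\delta/8$ of each set is exceptional.

For non-exceptional points put $\psi(x)=\varphi(x)-\E\varphi(x')$ and $\psi(y)=\varphi(y)-\E\varphi(y')$. For exceptional points put $\psi=0$. If $x,x'$ are not exceptional, then
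$$
\la\psi(x),\psi(x')\ra=b(x)+b(x')-a_X-r(x,x').
$$
This is at most $4D$, and it is at most $50a/\delta$ when $x\ne x'$. The same holds in $Y$. With $T=100a/\delta$, Lemma \ref{l:moment} gives
\begin{equation}\label{f:moments}
\E\la\psi(x),\psi(x')\ra^{2t}\le T^{2t},\qquad\E\la\psi(y),\psi(y')\ra^{2t}\le T^{2t}.
\end{equation}

Now let $\alpha(x)=\E_yr(x,y)$ and $\alpha(y)=\E_xr(x,y)$. Suppose that $\alpha(x)<3a/4$ for more than a proportion $\delta/8$ of $X$. Taking these points as $X'$, and $Y'=Y$, we make the left-hand side of (\ref{f:split}) at least $\delta a/32$. So we may assume that this happens neither for $X$ nor for $Y$. Then at least $\delta|X||Y|/2$ contacts have non-exceptional ends and satisfy
$$
M(x,y):=\la\psi(x),\psi(y)\ra=\alpha(x)+\alpha(y)-a-r(x,y)\ge a/4 .
$$
Put $\Sigma_X=\E\psi(x)\psi(x)^\top$ and $\Sigma_Y=\E\psi(y)\psi(y)^\top$. We have shown that
$$
\tr(\Sigma_X\Sigma_Y)=\E M(x,y)^2\ge\delta a^2/32\ge\delta^9T^2 .
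$$

By Lemma \ref{l:eig}, both matrices have Hilbert--Schmidt norm at most $T$. In particular $\E M^2\le T^2$. By the same lemma and the Cauchy--Schwarz inequality, the eigenvalues of $\Sigma_X$ not exceeding $T/t$ contribute at most $T^2\sqrt{5/t}\le\delta^9T^2/2$ to the trace. There are at most $t^2$ other eigenvalues. So $\Sigma_X$ has a unit eigenvector $e$, with eigenvalue $\lambda$, such that
$$
\lambda\la e,\Sigma_Ye\ra\ge\kappa T^2,\qquad\kappa:=\delta^9/(2t^2).
$$
For the function $g(u)=\la\psi(u),e\ra/\sqrt T$ this means that
$$
\E\,g(x)M(x,y)g(y)=\la\Sigma_Xe,\Sigma_Ye\ra/T\ge\kappa T .
$$

By (\ref{f:tensor}) and (\ref{f:moments}), $\E g(x)^4\le T^{-2}\|\E\psi(x)^{\otimes4}\|\le1$, and likewise on $Y$. Replace $g$ by zero wherever $|g|>B:=4/\kappa$, and call the result $g_1$. On each of $X,Y$ we have $\|g\|_2\le1$ and $\|g-g_1\|_2\le1/B$. Hence
$$
\E\,g_1(x)M(x,y)g_1(y)\ge\kappa T-2T/B=\kappa T/2 .
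$$
Let $g_2$ be obtained from $g_1$ by subtracting its mean on each of $X,Y$. Since $g_1$ vanishes at the exceptional points, the left-hand side equals
$$
-\E\,g_2(x)g_2(y)(r(x,y)-a).
$$
Finally $|g_2|\le2B$, so $g_2=\int_0^{2B}(1_{\{g_2>z\}}-1_{\{g_2<-z\}})\,dz$. Therefore some rectangle makes the left-hand side of (\ref{f:split}) at least $\kappa T/(32B^2)\ge\kappa^3a/512$. This is at least $\delta^{C_1}a$ for a suitable $C_1$.
$\hfill\Box$

\begin{proposition}\label{p:gram}
Let $C_2$ be a sufficiently large absolute constant and $\gamma=D^{-\delta^{-C_2}}$. Suppose that $|X|,|Y|\ge\gamma^{-2}$ and that every $X_1\subset X$ with $|X_1|\ge\gamma|X|$ is spread. Then there are at most $3\delta|X||Y|$ contacts.
\end{proposition}

{\bf Proof.}
Put $\eta=\delta^{C_1}$ and $J=\lceil8\eta^{-2}\log(2D/\delta)\rceil$. We choose $C_2$ so that $4^J\gamma\le\delta$ and $\gamma^{-1}\ge(4D)^{2t+1}$, with $t$ as in Lemma \ref{l:split}.

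Call a rectangle $X_1\times Y_1$ {\it active} if $|X_1|\ge\gamma|X|$, $|Y_1|\ge\gamma|Y|$ and at least a proportion $\delta$ of its pairs are contacts. Let $a$ be the mean of $r$ on an active rectangle. By Lemma \ref{l:split}, $a\ge1/4$, and the rectangle splits into at most four rectangles whose relative masses $\mu_i$ and means $a_i\ge0$ satisfy $\sum\mu_i|a_i-a|\ge\eta a$. Put $z_i=\sqrt{a_i/a}$, so that $\sum\mu_iz_i^2=1$. By the Cauchy--Schwarz inequality,
$$
\eta^2\le\sum\mu_i(z_i+1)^2\cdot\sum\mu_i(z_i-1)^2\le8\Big(1-\sum\mu_iz_i\Big).
$$
In other words,
$$
\sum\mu_i\sqrt{a_i}\le(1-\eta^2/8)\sqrt a .
$$

Start from $X\times Y$ and perform $J$ rounds, splitting every active rectangle in each round. Consider the sum, over active rectangles, of the mass times the square root of the mean of $r$. Initially it is at most $\sqrt D$, and each round multiplies it by at most $1-\eta^2/8$. At the end the active rectangles therefore have total mass at most $2\sqrt D\,e^{-J\eta^2/8}\le\delta$.

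The final partition has at most $4^J$ members, so those with a short side have total mass at most $4^J\gamma\le\delta$. In each of the remaining rectangles the proportion of contacts is less than $\delta$.
$\hfill\Box$

\section{On smooth sums}\label{sec:smooth}

In this section we prove Theorem \ref{t:smooth}. Replacing $Y$ by $-Y$, we count smooth differences. It suffices to obtain the bound $14\delta|X||Y|$ for $\delta\le1/10$, since we can then rescale $\delta$ and increase $C$. Put
$$
m=|P|+1,\qquad\beta=\delta/m,\qquad\lambda=\log(4/\delta),\qquad D=5m/\beta^3,
$$
and let $\gamma$ be as in Proposition \ref{p:gram}.

One of the first $m$ primes exceeding $e^{100\lambda}$ lies outside $P$. Call it $p_0$. By Chebyshev's estimates, $p_0\le(m/\delta)^{O(1)}$. Split $X$ and $Y$ into residue classes modulo $p_0$. Classes containing less than a proportion $\delta/p_0$ of their set account for at most $2\delta|X||Y|$ pairs, and two equal classes give no smooth differences.

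It is therefore enough to prove the bound $12\delta|X||Y|$ when $X$ lies in one class modulo $p_0$, $Y$ lies in another, and
\begin{equation}\label{f:size}
|X|,|Y|\ge2\delta^{-1}\gamma^{-3}.
\end{equation}
Here we have used that $2p_0\delta^{-2}\gamma^{-3}\le(|P|+2)^{\delta^{-C}}$ for large $C$.

\bigskip

{\bf Cells.}
Let $V=X\cup Y$, take $J$ with $2^J$ larger than the diameter of $V$, and let $0\le\theta<2^J$ be an integer. We define $m$ families of weighted subsets of $V$, called {\it cells}. For each $p\in P$ we take the intersections of $V$ with the residue classes modulo $p^j$, where $j\ge1$ and $p^j\le2^J$, each with weight $\log p$. The last family consists of the intersections of $V$ with the intervals $\theta+2^j[i,i+1)$, where $i\in\Z$ and $0\le j\le J$, each with weight $\log2$. Empty cells are omitted, and equal cells are kept with multiplicity. Any two cells of one family are nested or disjoint.

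Write $w_I$ for the weight of a cell $I$, and put
$$
h=(J+1)\log2,\qquad R(u,v)=h-\sum_{I\ni u,v}w_I .
$$
Let $u\ne v$, and let $j(u,v)$ be the number of levels $j$ at which $u$ and $v$ lie in different intervals. Then $R(u,v)$ is $j(u,v)\log2$ minus the logarithm of the largest $P$-smooth divisor of $|u-v|$. Every level with $2^j\le|u-v|$ separates $u$ from $v$, so $j(u,v)>\log_2|u-v|$. Consequently, for $u\ne v$,
\begin{equation}\label{f:R}
R(u,v)\ge0,\quad\mbox{and}\quad R(u,v)\ge\log p_0\ge100\lambda\ \mbox{ if }u,v\in X\mbox{ or }u,v\in Y .
\end{equation}

For random $\theta$, level $j$ separates $u$ from $v$ with probability at most $2^{-j}|u-v|$. The separating levels form an initial segment. So, with $L=\lceil\log_2(1/\delta)\rceil$, the probability that $j(u,v)>\log_2|u-v|+L+1$ is at most $\delta$. Fix $\theta$ for which this happens for at most $\delta|X||Y|$ pairs in $X\times Y$. Any other pair with smooth difference satisfies
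$$
R(x,y)\le(L+1)\log2\le\lambda .
$$
Call $(x,y)\in X\times Y$ {\it close} if $R(x,y)\le\lambda$. We must show that there are at most $11\delta|X||Y|$ close pairs.

\bigskip

{\bf The choice of a scale.}
The function $R$ is not bounded in terms of $|P|$, so Proposition \ref{p:gram} does not apply directly. Given a non-empty $Z\subset V$, call a cell $I$ {\it small} for $Z$ if $|I\cap Z|<\beta|Z|$, {\it large} if $|I\cap Z|>(1-\beta)|Z|$, and {\it middle} otherwise. Let $s(Z)$ be the total weight of the middle cells.

\begin{lemma}\label{l:scale}
Let $X^*\subset X$ and $Z\subset Y$, with $|Z|\ge\delta\gamma|Y|$. Suppose that $s(X_1)\ge s(Z)$ for every $X_1\subset X^*$ with $|X_1|\ge\delta\gamma|X|$. Then $X^*\times Z$ contains at most $5\delta|X||Z|$ close pairs. The same holds with the roles of $X$ and $Y$ exchanged.
\end{lemma}

{\bf Proof.}
Write $s=s(Z)$. Unless stated otherwise, cells are classified with respect to $Z$.

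In each family, the small cells containing a given $x$ form a chain. Hence $x$ shares a small cell with at most $m\beta|Z|=\delta|Z|$ points of $Z$. The large cells of a family also form a chain. Hence the set $Z_0$ of points of $Z$ lying in all large cells has $|Z_0|\ge(1-\delta)|Z|$. At the cost of $2\delta|X||Z|$ pairs, we consider only close pairs in $X^*\times Z_0$ which share no small cell.

Define $R_0$ in the same way as $R$, but using only middle and large cells. Then $R_0\ge R$, with equality on the pairs under consideration. Let $h_0$ be $h$ minus the total weight of the large cells. Applying (\ref{f:R}) to two points of $Z_0$, we see that $h_0\ge0$. Let $\ell(u)$ be the total weight of the large cells which do not contain $u$.

For $y\in Z_0$ we have $R_0(x,y)\ge h_0+\ell(x)-s$. So all our pairs lie in $X_0\times Z_0$, where
$$
X_0=\{x\in X^*:h_0+\ell(x)\le s+\lambda\}.
$$
We may assume that $|X_0|>\delta|X|$, since otherwise we are done. For all $u,v\in X_0\cup Z_0$, equal or not,
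\begin{equation}\label{f:R0}
-s\le R_0(u,v)\le h_0+\ell(u)+\ell(v)\le2(s+\lambda).
\end{equation}

Let $X_1\subset X_0$ and $|X_1|\ge\gamma|X_0|$. We claim that the mean of $R_0$ over ordered pairs of distinct points of $X_1$ is at least
$$
\rho:=\max\{\beta^3s/(2m),\,100\lambda\}.
$$
The bound $100\lambda$ follows from (\ref{f:R}). For the other bound we may assume $s>0$. By hypothesis $s(X_1)\ge s$. Consider the cells of one family which are middle for $X_1$. Distinct minimal ones are disjoint, so there are at most $1/\beta$ of them, and the cells containing a given minimal one form a chain. Thus there is a chain $\mathcal C$ of cells, all middle for $X_1$, of total weight at least $s':=\beta s/m$.

Choose numbers $0\le w'_I\le w_I$, $I\in\mathcal C$, whose sum is exactly $s'$, and put
$$
R_1(u,v)=R_0(u,v)-\sum_{\substack{I\in\mathcal C,\ I\ni u,v\\ I\text{ small for }Z}}w'_I .
$$
Then $R\le R_1\le R_0$, and $R_1(u,u)\ge-2s$ on $X_1$. The matrix $h-R_1$ is the Gram matrix of vectors with coordinates $\sqrt{w''_I}\,1_I(u)$, where all $w''_I\ge0$ and $w''_I\ge w'_I$ for $I\in\mathcal C$.

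Let $U$ be the part of $X_1$ inside the smallest cell of $\mathcal C$, and let $W$ be the part outside the largest. These sets are disjoint, and each has at least $\beta|X_1|$ elements. Their centroids differ by $\sqrt{w''_I}$ in every coordinate $I\in\mathcal C$. As in (\ref{f:centroid}),
$$
s'\le2\E_{U\times W}R_1-\E_{U\times U}R_1-\E_{W\times W}R_1\le2\E_{U\times W}R_0+\frac{4s}{\beta|X_1|}.
$$
By (\ref{f:size}), $|X_1|\ge\gamma^{-1}\ge8m/\beta^2$, so the last term is at most $s'/2$. Thus $\E_{U\times W}R_0\ge s'/4$. Since $R_0\ge0$ off the diagonal, the mean in question is at least $2\beta^2\cdot s'/4=\beta^3s/(2m)$. This proves the claim.

Now apply Proposition \ref{p:gram} to the sets $X_0,Z_0$ and the function $r=R_0/\rho$, which is a constant minus a Gram matrix. Condition (\ref{f:r}) follows from (\ref{f:R}) and (\ref{f:R0}). The sizes are at least $\gamma^{-2}$ by (\ref{f:size}), and the required subsets are spread by the claim. Each of our pairs is a contact, because $\lambda\le\rho/100$. So there are at most $3\delta|X_0||Z_0|$ of them.
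$\hfill\Box$

\bigskip

{\bf Proof of Theorem \ref{t:smooth}.}
Start with $X^*=X$ and $Y^*=Y$. As long as $|X^*|\ge\delta|X|$ and $|Y^*|\ge\delta|Y|$, consider all subsets of $X^*$ of size at least $\delta\gamma|X|$ together with all subsets of $Y^*$ of size at least $\delta\gamma|Y|$. Choose among them a set $Z$ with the least $s(Z)$, and remove it from $X^*$ or $Y^*$.

By Lemma \ref{l:scale}, this removes from $X^*\times Y^*$ at most $5\delta|X||Z|$ close pairs if $Z\subset Y$, and at most $5\delta|Z||Y|$ if $Z\subset X$. In total at most $10\delta|X||Y|$ close pairs are removed. When the process stops, $|X^*||Y^*|\le\delta|X||Y|$. Hence there are at most $11\delta|X||Y|$ close pairs, as was required.
$\hfill\Box$

\section{On large deviations}\label{sec:dev}

Let $N\ge3$ and $x_1,\dots,x_s,y_1,\dots,y_s\in[N]$. Call an index pair $(i,j)$ {\it private} if $x_i+y_j$ has a prime factor which divides no $x_{i'}+y_{j'}$ with $(i',j')\ne(i,j)$. We say that a function $F$ is {\it $(N,s)$-balanced} if, for every choice of these $2s$ numbers,
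\begin{equation}\label{f:bal}
\Big|\sum_{(i,j)\ \rm private}F(x_i+y_j)\Big|\le5s^{3/2}\sqrt{\log N}.
\end{equation}

\begin{lemma}\label{l:bal}
{\rm(a)} Let $F$ be as in Theorem \ref{t:main}. Almost surely, for all sufficiently large $N$, the function $F$ is $(N,s)$-balanced for every $s\ge1$.

{\rm(b)} Let $N$ and $q$ be as in Theorem \ref{t:char}. All but $O(q/N^2)$ characters modulo $q$ are $(N,s)$-balanced for every $s\le\lceil\log^{3/2}N\rceil$.
\end{lemma}

{\bf Proof.}
Fix the $2s$ numbers. For each private pair choose a prime as in the definition, and condition on the values of the random multiplicative function at all other primes. The terms in (\ref{f:bal}) become independent. In the Steinhaus case the values $f(x_i+y_j)$ are uniform on the circle. In the Rademacher case each is either identically zero or a uniform sign. So in all cases we have at most $s^2$ independent terms of mean zero and modulus at most $1$.

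By Hoeffding's inequality for the real and imaginary parts, (\ref{f:bal}) fails with probability at most $4N^{-4s}$. Summing over the $N^{2s}$ choices and over $s$ gives $O(N^{-2})$. Part (a) follows from the Borel--Cantelli lemma.

For (b), put $k=\lceil2s\log N\rceil$. Then $(2N)^k<q$, so two products of $k$ elements of $[2N]$ are congruent modulo $q$ only if they are equal. By orthogonality, the $2k$-th moment over all characters of the left-hand side of (\ref{f:bal}) is the same as for the Steinhaus function. By the independence shown above, it is at most $k!\,s^{2k}$. Hence the proportion of characters for which this side exceeds $es\sqrt k$ is at most $e^{-2k}\le N^{-4s}$. Since $es\sqrt k\le5s^{3/2}\sqrt{\log N}$, the same union bound applies.
$\hfill\Box$

\bigskip

The next statement shows that, for a balanced function, smooth sums are the only obstacle to cancellation.

\begin{proposition}\label{p:reduce}
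Let $0<\delta\le1/2$ and $s=\lceil\delta^{-2}\log N\rceil$. Let $F$ be $(N,s)$-balanced, with $|F|\le1$, and let $X,Y\subset[N]$ have at least $2s^2/\delta$ elements each. Then there is a set of primes $P$ with $|P|\ll\delta^{-10}\log^5N$ such that
$$
|\sigma_F(X,Y)|\ll\delta+\tau,
$$
where $\tau$ is the proportion of pairs in $X\times Y$ with $P$-smooth sum.
\end{proposition}

{\bf Proof.}
Put $\beta=\delta/s^2$. Let $P$ consist of the primes $p\le2N$ for which some class modulo $p$ contains more than a proportion $\beta$ of $X$ or of $Y$. If this holds for $X$, then $p$ divides $x-x'$ for at least $\beta^2|X|^2/2$ ordered pairs with $x\ne x'$. Each such difference has at most $\log_2N$ prime factors. The same applies to $Y$, and so
$$
|P|\le4\beta^{-2}\log_2N\ll\delta^{-10}\log^5N .
$$

Choose $x_1,\dots,x_s\in X$ and $y_1,\dots,y_s\in Y$ independently and uniformly. With probability $1-\tau$ the number $x_i+y_j$ has a prime factor outside $P$. Condition on such $x_i,y_j$, and let $p$ be the least such factor. Every other sum $x_{i'}+y_{j'}$ contains a variable independent of $x_i,y_j$, so it is divisible by $p$ with probability at most $\beta$. Hence the expected proportion of pairs which are not private is at most $\tau+\delta$.

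The sample mean $s^{-2}\sum_{i,j}F(x_i+y_j)$ has expectation $\sigma_F(X,Y)$. Its variance is at most $2/s\le2\delta^2$, because terms in different rows and different columns are independent. So there is a sample for which the error of the sample mean and the proportion of non-private pairs add up to $O(\delta+\tau)$. By (\ref{f:bal}), the private pairs contribute at most $5\sqrt{(\log N)/s}\le5\delta$ to its mean.
$\hfill\Box$

\section{The proof of the main result}\label{sec:main}

We prove Theorems \ref{t:main} and \ref{t:char} together. By Lemma \ref{l:bal}, we may assume that $N$ is large and that $F$ is $(N,s)$-balanced for all $s$, or, in the case of a character, for all $s\le\lceil\log^{3/2}N\rceil$.

Put $u=\log K/\log\log N$, so that $u\le\log N$. Estimate (\ref{f:main1}) is trivial for bounded $u$, so let $u$ be large. Let $C\ge2$ be the constant in Theorem \ref{t:smooth}, and take $\delta=u^{-1/(2C)}$. Then $\delta\ge(\log N)^{-1/4}$, and hence $s=\lceil\delta^{-2}\log N\rceil\le\lceil\log^{3/2}N\rceil$. Since $K=(\log N)^u\ge2s^2/\delta$, Proposition \ref{p:reduce} applies. It gives a set $P$ with $|P|+2\le\log^8N$. Therefore
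$$
(|P|+2)^{\delta^{-C}}\le(\log N)^{8\sqrt u}\le K,
$$
and Theorem \ref{t:smooth} shows that $\tau\le\delta$. Thus $|\sigma_F(X,Y)|\ll\delta$. This proves (\ref{f:main1}) and Theorem \ref{t:char}.

For (\ref{f:main2}), put $v=\log K/\sqrt{\log N}$ and $\delta=e^{-v}$. By assumption $v\ge\log\log N$. So $2s^2/\delta=e^{O(v)}\le K$, and Proposition \ref{p:reduce} gives a set $P$ with $(|P|+2)\log2N=e^{O(v)}$. By Proposition \ref{p:model},
$$
\tau\ll\exp\left(-\frac{c'(\log K)^2}{v\log N}\right)=e^{-c'v}
$$
with an absolute $c'>0$. Hence $|\sigma_F(X,Y)|\ll e^{-v}+e^{-c'v}$, which is (\ref{f:main2}).
$\hfill\Box$

\section{Appendix}

{\bf Proof of Lemma \ref{l:eig}.}
The first bound holds because $\sum\lambda_i^2=\E\la\psi,\psi'\ra^2\le T^2$.

Let $Q$ be obtained from $\E\psi\psi^\top$ by replacing the eigenvalues greater than $T/t$ by zero. Put $\nu=\tr Q^2$, so that $\E\la\psi,Q\psi\ra=\nu$. Let $\xi,\xi'$ be centred Gaussian vectors with covariance $Q$, independent of each other and of $\psi$. By Jensen's inequality,
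$$
\E\la\psi,\xi\ra^{2t}=(2t-1)!!\,\E\la\psi,Q\psi\ra^t\ge(2t-1)!!\,\nu^t .
$$
On the other hand, with independent standard normal variables $g_i$,
$$
\E\la\xi,\xi'\ra^{2t}=(2t-1)!!\,\E\Big(\sum_{\lambda_i\le T/t}\lambda_i^2g_i^2\Big)^t\le(2t-1)!!\,\left(\nu+2T^2/t\right)^t .
$$
To see the last inequality, note that multiplying a monomial $\prod_l g_l^{2k_l}$ by $g_i^2$ multiplies its expectation by $2k_i+1$. So passing from the $k$-th to the $(k+1)$-st power of the sum multiplies the expectation by at most $\nu+2k(T/t)^2$.

By (\ref{f:tensor}) and the Cauchy--Schwarz inequality,
$$
\left(\E\la\psi,\xi\ra^{2t}\right)^2\le\E\la\psi,\psi'\ra^{2t}\cdot\E\la\xi,\xi'\ra^{2t}.
$$
Combining these estimates with $(2t-1)!!\ge t!\ge(t/e)^t$, we get
$$
t\nu^2/e\le T^2(\nu+2T^2/t).
$$
Thus $z=t\nu/T^2$ satisfies $z^2\le e(z+2)$, and so $z<5$.
$\hfill\Box$

\begin{thebibliography}{99}

\bibitem{BNR} J. Benatar, A. Nishry, B. Rodgers, {\it Moments of polynomials with random multiplicative coefficients}, Mathematika 68 (2022).

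\bibitem{CG} B. Chor, O. Goldreich, {\it Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. 17 (1988).

\bibitem{EH} C. Elsholtz, A. J. Harper, {\it Additive decompositions of sets with restricted prime factors}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{EST} P. Erd\H os, C. L. Stewart, R. Tijdeman, {\it Some diophantine equations with many solutions}, Compositio Math. 66 (1988).

\bibitem{ET} P. Erd\H os, P. Tur\'an, {\it On a problem in the elementary theory of numbers}, Amer. Math. Monthly 41 (1934).

\bibitem{Ev} J.-H. Evertse, {\it On equations in $S$-units and the Thue--Mahler equation}, Invent. Math. 75 (1984).

\bibitem{FK} A. Frieze, R. Kannan, {\it Quick approximation to matrices and applications}, Combinatorica 19 (1999).

\bibitem{Gal} P. X. Gallagher, {\it A larger sieve}, Acta Arith. 18 (1971).

\bibitem{Green} B. Green, {\it Counting sets with small sumset, and the clique number of random Cayley graphs}, Combinatorica 25 (2005).

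\bibitem{GST} K. Gy\H ory, C. L. Stewart, R. Tijdeman, {\it On prime factors of sums of integers I}, Compositio Math. 59 (1986).

\bibitem{KS} S. V. Konyagin, I. D. Shkredov, {\it On subgraphs of random Cayley sum graphs}, European J. Combin. 70 (2018).

\bibitem{Lewko} M. Lewko, {\it The Vinogradov system in finite fields and two-source extractors with arbitrarily small min-entropy rate}, arXiv:2611.34837.

\bibitem{Li23} X. Li, {\it Two source extractors for asymptotically optimal entropy, and (many) more}, Proc. FOCS 2023.

\bibitem{Li26} X. Li, {\it Asymptotically optimal two source extractors for arbitrary constant entropy rate}, arXiv:2611.32086.

\bibitem{M} R. Mrazovi\'c, {\it Extractors in Paley graphs: a random model}, European J. Combin. 54 (2016).

\bibitem{M2} R. Mrazovi\'c, {\it A random model for the Paley graph}, Q. J. Math. 68 (2017).

\bibitem{Sid} V. M. Sidelnikov, {\it New bounds for densest packing of spheres in $n$-dimensional Euclidean space}, Mat. Sb. 95 (1974).

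\end{thebibliography}

\end{document}
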